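\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newenvironment{remark}{\medskip\noindent{\it Remark:\/} }{\medskip}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Random matrices with external source]{Large $n$ limit of random matrices with external source: general potentials and general sources}
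\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Hermitian ensemble
\[ \frac1{Z_n}e^{-n\Tr(V(M)-AM)}dM, \]
where $V$ is any $C^2$ potential of superlinear growth and $A$ is any bounded source with a limiting eigenvalue distribution. We prove that the eigenvalues of $M$ have a continuous limiting density, and that the correlation kernel tends to the sine kernel at every point where this density is positive. No convexity, symmetry or smallness is assumed, and $A$ may have any number of distinct eigenvalues. Where $V$ is analytic we also obtain the Airy kernel at regular edge points and the Pearcey kernel at regular cusps. Bulk universality for the two-matrix model with general potentials follows. The proof rests on a variance bound valid in every polynomial ensemble and on an exact differential identity for ratios of characteristic polynomials.
\end{abstract}
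\maketitle

\section{Introduction}

This paper is about the local eigenvalue correlations of the ensemble
\begin{equation}\label{model}
\frac1{Z_n}e^{-n\Tr(V(M)-AM)}dM
\end{equation}
of $n\times n$ Hermitian matrices. Our standing assumptions are these.
\begin{itemize}
\item $V\in C^2(\R)$, and $V(x)/|x|\to+\infty$ as $|x|\to\infty$.
\item $A=A_n$ is Hermitian, $\|A_n\|\le\alpha$, and the normalized eigenvalue counting measures of $A_n$ converge weakly to a measure $\nu$.
\end{itemize}

P.~Zinn-Justin \cite{ZJ} argued that the sine kernel should govern the bulk of (\ref{model}) for general $V$ and $A$. For $V(x)=x^2/2$ and a source with eigenvalues $\pm a$ of equal multiplicity, the sine and Airy limits were proved by Bleher and Kuijlaars \cite{BK1} for $a>1$, and by Aptekarev, Bleher and Kuijlaars \cite{ABK} for $0<a<1$. At $a=1$ the Pearcey kernel appears \cite{BrH,TW,BK3}. The Gaussian case is now well understood for general sources, see \cite{Sh1,Sh2,CP,EKS}.

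For other potentials the known results require a special structure. The Riemann-Hilbert analysis has been carried out for the symmetric source $\pm a$ with quartic $V$ \cite{McL,ALT} and with even polynomial $V$ \cite{BDK}, and for equispaced sources with strongly convex analytic $V$ \cite{CW}. The transport method of Figalli and Guionnet \cite{FG} covers uniformly convex $V$ and sufficiently small sources. For a general polynomial $V$ and two source eigenvalues, Mart\'inez-Finkelshtein and Silva \cite{MFS} describe the possible limiting densities, assuming that the zeros of the average characteristic polynomial stay bounded. We remove all of these restrictions in the bulk.

The eigenvalues of $M$ have a joint density proportional to
\begin{equation}\label{jpdf}
\Delta(\la)^2I(\la)\prod_{j=1}^ne^{-nV(\la_j)},\qquad
I(\la)=\int_{U(n)}e^{n\Tr(AU\diag(\la)U^*)}dU,
\end{equation}
where $\Delta$ is the Vandermonde determinant. By the Harish-Chandra/Itzykson-Zuber formula the density has the form
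\begin{equation}\label{polyens}
\Delta(\la)\det\big(f_j(\la_k)\big)_{j,k=1}^n .
\end{equation}
Any probability density of this form, where the $f_j$ have finite moments, is called a polynomial ensemble. It is determinantal. We use the correlation kernel $K_n(x,y)$ that is a polynomial of degree $<n$ in $x$, lies in the span of the $f_j$ in $y$, and reproduces polynomials of degree $<n$. The kernel of \cite{ABK} is a conjugate of this one. We write $\tr=\frac1n\Tr$, and $\HH$ for the upper half-plane.

Our first result concerns the global regime.

\begin{theo}\label{theo1}
There is a compactly supported probability measure $\sigma$ on $\R^2$, depending only on $V$ and $\nu$, such that
\[ \tr\big(f(M)\varphi(A)\big)\to\iint f(t)\varphi(a)\,\sigma(dt,da) \]
in probability for all bounded continuous $f$ and $\varphi$. The first marginal of $\sigma$ has a continuous density $\rho$. If $\rho(x_0)>0$ and $V$ is real analytic near $x_0$, then $\rho$ is real analytic near $x_0$.
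\end{theo}

Put $g(z)=\int(z-t)^{-1}\rho(t)\,dt$ for $z\in\HH$. At a real point $x_0$ we write $m_0$ for the boundary value of $g$, and $y_0=V'(x_0)-m_0$. For a real number $m_n$ we set
\[ \hat K_n(x,y)=e^{-nm_n(x-y)}K_n(x,y), \]
which gives the same correlation functions as $K_n$. The main result is the following.

\begin{theo}\label{theo2}
Let $\rho(x_0)>0$, let $x_n\to x_0$, and take $m_n=\Re m_0$. Then, uniformly for $u,v$ in compact subsets of $\R$,
\[ \lim_{n\to\infty}\frac1{n\rho(x_0)}\hat K_n\Big(x_n+\frac u{n\rho(x_0)},x_n+\frac v{n\rho(x_0)}\Big)=\frac{\sin\pi(u-v)}{\pi(u-v)} . \]
\end{theo}

Next we turn to points where $\rho$ vanishes. Suppose that $V$ is real analytic near $x_0$ and that, for some $\rho_1>0$, one of the following holds as $x\to x_0$:
\begin{itemize}
\item \emph{edge} ($k=2$): $\rho(x)=0$ for $x>x_0$, and $\rho(x)\sim\frac{\rho_1}\pi(x_0-x)^{1/2}$ for $x<x_0$;
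\item \emph{cusp} ($k=3$): $\rho(x)\sim\frac{\sqrt3\rho_1}{2\pi}|x-x_0|^{1/3}$.
\end{itemize}
Left edges are covered by reflection. We call $x_0$ \emph{regular} if
\begin{equation}\label{reg1}
\liminf_{n\to\infty}\operatorname{dist}(y_0,\operatorname{spec}A_n)>0
\end{equation}
and, in the case of an edge, also
\begin{equation}\label{reg2}
\iint\frac{V'(x_0)-V'(t)}{x_0-t}\,\frac{\sigma(dt,da)}{(y_0-a)^3}\ne0 .
\end{equation}

\begin{theo}\label{theo3}
Let $x_0$ be a regular edge or cusp, and put $\delta=(\rho_1n)^{-k/(k+1)}$. Let $x_n\to x_0$, $m_n\to m_0$ and $\tau_n$ be the real sequences defined in {\rm(\ref{centre})}. Then the following limits hold uniformly for $u,v$ in compact subsets of $\R$.
\begin{enumerate}
\item[\rm(a)] At an edge,
\[ \delta\hat K_n(x_n+\delta u,x_n+\delta v)\to\frac{\Ai(u)\Ai'(v)-\Ai'(u)\Ai(v)}{u-v}. \]
\item[\rm(b)] At a cusp, along any subsequence on which $\tau_n\to\tau\in\R$,
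\[ \delta\hat K_n(x_n+\delta u,x_n+\delta v)\to\frac{p''(u)q(v)-p'(u)q'(v)+p(u)q''(v)+\tau p(u)q(v)}{u-v}. \]
Here
\begin{align*}
p(u)&=\frac1{2\pi i}\int_{-i\infty}^{i\infty}e^{u\xi-\xi^4/4-\tau\xi^2/2}d\xi,\\
q(v)&=\frac1{2\pi i}\Big(\int_{e^{-3\pi i/4}\infty}^{e^{-\pi i/4}\infty}+\int_{e^{\pi i/4}\infty}^{e^{3\pi i/4}\infty}\Big)e^{-v\xi+\xi^4/4+\tau\xi^2/2}d\xi .
\end{align*}
\end{enumerate}
\end{theo}

\begin{remark}
Condition (\ref{reg1}) cannot be dropped. For $V(x)=x^2/2$ and $A=\diag(1,0,\dots,0)$ we have $x_0=2$ and $y_0=1$, and the edge limit is not the Airy kernel \cite{Pe}. At the rightmost point of $\supp\rho$, condition (\ref{reg2}) follows from (\ref{reg1}). Both conditions hold there if $\supp\nu$ is finite and the spectra of $A_n$ converge to it. These two facts are shown in Section 6. We do not know whether (\ref{reg2}) is needed at interior edges.
\end{remark}

\begin{remark}
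The point $x_n$ is the branch point of a finite $n$ spectral curve. It has to depend on $n$, since no rate of convergence to $\nu$ is assumed. For general $V$ we do not estimate $x_n-x_0$ or $\tau_n$. For $V(x)=x^2/2$ the curve is $m=\tr(z-m-A)^{-1}$. With the source $\pm a$ and $\xi=z-m$ this is the cubic of \cite{ABK}, so $x_n=x_0$, and Theorems \ref{theo2} and \ref{theo3} contain the main theorem of that paper.
\end{remark}

Theorem \ref{theo2} has a consequence for the two-matrix model
\begin{equation}\label{twomatrix}
\frac1{Z_n}e^{-n\Tr(V(M_1)+W(M_2)-cM_1M_2)}dM_1\,dM_2,\qquad c\in\R\setminus\{0\},
\end{equation}
in which the eigenvalues of $M_1$ also form a polynomial ensemble. The earlier rigorous work that we know of treats even polynomial $V$ with even quartic $W$ \cite{DK,Mo,DKM}, or weak coupling \cite{FG}.

\begin{theo}\label{theo4}
Let $V,W\in C^2(\R)$ be such that $V(x)/x^2$ and $W(x)/x^2$ tend to $+\infty$ as $|x|\to\infty$. Then the eigenvalues of $M_1$ in {\rm(\ref{twomatrix})} have a continuous limiting density $\rho$, and Theorem {\rm\ref{theo2}} holds for their correlation kernel.
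\end{theo}

We do not use a Riemann-Hilbert problem. The object of study is the average $R(z,w)$ of $\det(z-M)/\det(w-M)$. From the determinantal formula for such averages in \cite{ASW} we deduce a variance bound for $\Tr(z-M)^{-1}$, and also that $R$ has no zeros in $\HH\times\HH$. Unlike the variance bounds in \cite{Ha}, ours needs no information on recurrence coefficients. Integration by parts then gives an exact differential identity for $(\partial_z+\partial_w)R/(w-z)$, which we solve in the local limit.

Several of the underlying ideas are taken from earlier work. Bourgade and Huang \cite{BH} identify local limits by turning loop equations into linear differential equations for ratios of characteristic polynomials. We follow that strategy, although our equations are different and their characterization theorems are not used. The use of normal families to prove universality goes back to Lubinsky \cite{Lu}. The spectral curve of (\ref{model}) appears in \cite{McL,MFS}, and limiting distributions of coupled matrices were derived from spherical integrals in \cite{Gui}.

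Section 2 contains the estimates for general polynomial ensembles and Section 3 the loop equations. In Section 4 we construct the spectral curve and prove Theorem \ref{theo1}. The local limit of $R$ is computed in Section 5 for the bulk and in Section 6 for edges and cusps. In Section 7 we pass from $R$ to the kernel and prove the remaining theorems.

\section{Ratios of characteristic polynomials}

In this section $\la_1,\dots,\la_n$ form an arbitrary polynomial ensemble, and $M$ is a Hermitian matrix with these eigenvalues. We put $G(z)=(z-M)^{-1}$, $g_M(z)=\tr G(z)$ and $g_n(z)=\E g_M(z)$. We write $\|\cdot\|_2$ for the $L^2$ norm of a random variable. For $w\notin\R$ let
\[ F_0(z,w)=\frac{\det(z-M)}{\det(w-M)},\qquad R_0(z,w)=\E F_0(z,w). \]
We need two known formulas, see \cite{DF} and \cite[Theorem 2.3]{ASW}:
\begin{gather}
\frac{R_0(z,w)}{z-w}=\frac1{z-w}+\int\frac{K_n(z,y)}{w-y}\,dy,\label{cauchy}\\
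\det\Big(\frac1{z_i-w_j}\Big)_{i,j=1}^2\,\E\big[F_0(z_1,w_1)F_0(z_2,w_2)\big]=\det\Big(\frac{R_0(z_i,w_j)}{z_i-w_j}\Big)_{i,j=1}^2.\label{giambelli}
\end{gather}
Both follow from Andr\'eief's identity, applied to the determinant of the functions $1,x,\dots,x^{n-1},(x-w_j)^{-1}$ at the points $\la_k,z_i$.

\begin{lem}\label{lemvar}
Let $z,w\in\HH$ and $\Lambda=|z-\bar w|^2/(4\Im z\Im w)$.
\begin{enumerate}
\item[\rm(a)] $\Var\Tr G(w)\le1/(4(\Im w)^2)$. If $X$ is the real or imaginary part of $\Tr G(w)-\E\Tr G(w)$, then $\log\E e^{tX}\le t^2/(8(\Im w)^2)$ for all real $t$.
\item[\rm(b)] $R_0(z,w)\ne0$.
\item[\rm(c)] $\|F_0(z,w)\|_2\le\Lambda^{3/2}\exp\big(n\Re\int_w^zg_n\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $(z_1,z_2,w_1,w_2)=(z,\bar z,w,\bar w)$ in (\ref{giambelli}). This gives
\begin{equation}\label{second}
4\Im z\Im w\;\E|F_0(z,w)|^2=|z-\bar w|^2|R_0(z,w)|^2-|z-w|^2|R_0(z,\bar w)|^2 .
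\end{equation}
Subtract $4\Im z\Im w\,|R_0(z,w)|^2$ from both sides, divide by $|z-w|^2$, and let $z\to w$. We obtain
\[ 4(\Im w)^2\Var\Tr G(w)=1-|R_0(w,\bar w)|^2\le1 . \]
Tilting the density by $\prod_je^{f(\la_j)}$, with $f$ real and bounded, gives another polynomial ensemble. The second derivative of $\log\E e^{tX}$ is a variance in such an ensemble, and (a) follows.

By (\ref{second}) we have $0<\E|F_0|^2\le\Lambda|R_0|^2\le\Lambda(\E|F_0|)^2$, which proves (b). In the ensemble tilted by $|F_0|^{-1}$ the same inequality reads $\E|F_0|\,\E|F_0|^{-1}\le\Lambda$. By Jensen's inequality $\E|F_0|\le\Lambda\exp\E\log|F_0|$, and (c) follows.
\end{proof}

We now introduce local variables. Suppose that we are given real numbers $x_n\to x_0$, bounded real numbers $m_n$, and a scale $\delta\ge1/n$ with $n\delta^2\to0$. Put
\[ \eps=\frac1{n\delta},\qquad z=x_n+\delta\zeta,\qquad w=x_n+\delta\om,\qquad\tilde\la_j=\frac{\la_j-x_n}\delta . \]
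We define the random functions
\begin{gather*}
s(\zeta)=\frac{g_M(z)-m_n}\eps=\sum_j\frac1{\zeta-\tilde\la_j}-\frac{m_n}\eps,\\
F=e^{-nm_n(z-w)}F_0(z,w),\qquad D=\delta^2F\,\Tr\big(G(z)G(w)\big),
\end{gather*}
and their averages $s_n=\E s$, $R_n=\E F$ and $T_n=\E D$. Then $F=\exp\int_\om^\zeta s$ for $\zeta,\om\in\HH$, and
\begin{equation}\label{RT}
(\partial_\zeta+\partial_\om)R_n=(\om-\zeta)T_n,\qquad R_n(\zeta,\zeta)=1,\qquad T_n(\zeta,\zeta)=-s_n'(\zeta).
\end{equation}
The modulus $|F|$ is an even function of $\Im\zeta$ and of $\Im\om$, and it increases with $|\Im\zeta|$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{CS}
\delta^2\Tr|G(z)G(w)|\le\Big(\frac{|\Im s(\zeta)|\,|\Im s(\om)|}{\Im\zeta\,\Im\om}\Big)^{1/2},\qquad\zeta,\om\in\HH .
\end{equation}

\begin{lem}\label{lemcompact}
Suppose that $s_n(\zeta_0)$ is bounded for some $\zeta_0\in\HH$, and put $S=|s(\zeta_0)|$. Then $\sup_n\E e^{tS}<\infty$ for every $t$. We have $|s(\om)|\le CS/|\Im\om|$ on bounded sets, and $|F|\le e^{CS}$ on compact subsets of $\C\times\HH$. Every subsequence has a further subsequence along which $R_n\to R$ and $T_n\to T$ on $\C\times\HH$, and $s_n\to s_\infty$ on $\HH$, locally uniformly.
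\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{lemvar}(a). For bounded $\om$ we have
\[ |s(\om)-s(\zeta_0)|\le\frac C{|\Im\om|}\sum_j|\zeta_0-\tilde\la_j|^{-2}\le\frac{CS}{|\Im\om|}. \]
Integrating $s$ bounds $|F|$ for $\zeta\in\HH$, and the monotonicity in $|\Im\zeta|$ extends the bound to all $\zeta$. Montel's theorem and (\ref{RT}) give the last claim.
\end{proof}

\section{Loop equations}

We return to (\ref{model}). From (\ref{jpdf}) we have $|\partial\log I/\partial\la_n|\le n\alpha$. Jensen's inequality gives
\[ \int_{-1}^1\prod_{j<n}(y-\la_j)^2dy\ge C^{-n}\prod_{j<n}(1+|\la_j|)^2. \]
Hence the conditional density of $\la_n$ at $y$, given the other eigenvalues, is at most
\begin{equation}\label{tail}
C^n(1+|y|)^{2n}e^{n\alpha(|y|+1)-nV(y)},
\end{equation}
where $C$ depends only on $\max_{[-1,1]}|V|$. So there is an $L$ such that $\mathbb P(\|M\|>L)\le e^{-n}$.

We may therefore change $V$ outside $[-L-1,L+1]$ so that $V''$ becomes bounded, at a cost $O(e^{-n})$ in total variation. This does not affect the limit of $s_n$. By Lemma \ref{lemcompact} it does not affect the limit of $R_n$ either. \emph{In Sections 3--6 we assume that $V''$ is bounded.}

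We extend $V'$ to complex arguments by $V'(x+i\eta)=V'(x)+i\eta V''(x)$. When we work near a point where $V$ is assumed analytic, we use the analytic continuation instead. In both cases $(V'(z)-V'(t))/(z-t)$ is bounded and jointly continuous for $z$ in a compact set and $t\in\R$. We put
\[ P(z)=(V'(z)-V'(M))G(z). \]
For $z=x+i\eta\in\HH$ and a deterministic matrix $B$, define
\begin{equation}\label{Theta}
\begin{aligned}
\Theta(B)&=\tr B\big(V'(M)-A-g_M(z)\big)G(z)\\
&=\tr B\big[(V'(z)-g_M(z)-A)G(z)-P(z)\big].
\end{aligned}
\end{equation}

\begin{lem}\label{lemTheta}
We have $\E\Theta(B)=0$ and $\|\Theta(B)\|_2\le C\|B\|\theta$, where
\[ \theta=\frac1{n\eta}\Big(|\Im g_n(z)|+\eta+\frac1{n\eta}\Big). \]
\end{lem}

\begin{proof}
For a complex vector field $U$ on the space of Hermitian matrices, put
\[ \mathcal DU=n\Tr((V'(M)-A)U)-\operatorname{div}U. \]
Integrating by parts once and twice, we get $\E\,\mathcal DU=0$ and
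\[ \E|\mathcal DU|^2=\E\big[\operatorname{Trace}(dU\circ dU^*)+n\operatorname{Hess}(\Tr V)(U,U^*)\big]. \]
Take $U=GB$. Then $dU(H)=GHGB$, and the map $H\mapsto XHY$ has trace $\Tr X\Tr Y$. So $\mathcal DU=n^2\Theta(B)$, and the first term on the right is at most $\|B\|^2(\Tr G^*G)^2$. The second term is at most $n\|V''\|_\infty\|B\|^2\Tr G^*G$. It remains to use $\Tr G^*G=n|\Im g_M|/\eta$ and Lemma \ref{lemvar}(a).
\end{proof}

The next identity is the key to the local analysis. It is exact for every $n$.

\begin{lem}\label{lemloop}
Let $\zeta,\om\in\HH$, $X=G(z)$ and $Y=G(w)$. Put
\[ N=\E[(D+\delta^2FXY)Y],\qquad\tilde N=\E[(D-\delta^2FXY)X]. \]
Then $\tr N=(m_n-\eps\partial_\om)T_n$ and $\tr\tilde N=(m_n+\eps\partial_\zeta)T_n$. Moreover
\begin{align}
(V'(w)-m_n-A+\eps\partial_\om)N&=\E[(D+\delta^2FXY)P(w)],\label{loopw}\\
(V'(z)-m_n-A-\eps\partial_\zeta)\tilde N&=\E[(D-\delta^2FXY)P(z)].\label{loopz}
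\end{align}
\end{lem}

\begin{proof}
For a matrix function $\Phi$ let $(\Div\Phi)_{ij}=\sum_l\partial\Phi_{lj}/\partial M_{li}$. Integration by parts gives
\[ n\E[(V'(M)-A)\Phi]=\E\Div\Phi. \]
Put $\kappa=\Tr XY$ and
\[ \Phi=F_0(\kappa+XY)Y,\qquad\Psi=F_0(\kappa-XY)X. \]
Direct differentiation gives $\Tr\Phi=-\partial_w(F_0\kappa)$ and $\Tr\Psi=\partial_z(F_0\kappa)$. These are the two trace formulas.

For a scalar $\phi$ we have $\Div(\phi B)=\phi\Div B+(\nabla\phi)B$. We also have
\begin{gather*}
\nabla F_0=F_0(Y-X),\qquad\nabla\kappa=X^2Y+XY^2,\qquad\Div Y=(\Tr Y)Y,\\
\Div(XY^2)=(\Tr X)XY^2+\kappa Y^2+(\Tr XY^2)Y,
\end{gather*}
and the last two formulas hold with $X$ and $Y$ interchanged. Collecting terms, we find
\begin{align*}
\Div\Phi+\partial_w\Phi&=F_0\big[\kappa(Y-X)Y+(\Tr X-\Tr Y)XY^2\big],\\
\Div\Psi-\partial_z\Psi&=F_0\big[\kappa(Y-X)X+(\Tr X-\Tr Y)X^2Y\big].
\end{align*}
Both right-hand sides vanish, because $X-Y=(w-z)XY$. Now use $V'(M)Y=V'(w)Y-P(w)$ and the same relation for $X$, and multiply by $\delta^2e^{-nm_n(z-w)}$.
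\end{proof}

Under the hypothesis of Lemma \ref{lemcompact}, inequality (\ref{CS}) shows that the terms with $\delta^2FXY$ on the right of (\ref{loopw}) and (\ref{loopz}) are $O(1/n)$. This holds in the norm $\tr|\cdot|$, locally uniformly on $\HH\times\HH$.

\section{The spectral curve}

We first show that $g_M$ converges. We use the theorem of Guionnet and Zeitouni \cite{GZ}: if $A_n$ and $\diag(\la)$ have bounded norms and convergent eigenvalue distributions, then $n^{-2}\log I(\la)$ has a limit that depends only on the two limiting distributions. By compactness, for $\|A\|\le\alpha$ and $\la\in[-L,L]^n$, the quantity $n^{-2}\log I(\la)$ is then uniformly within $o(1)$ of a continuous function of the two counting measures.

Let $f$ be the real or imaginary part of $t\mapsto(z-t)^{-1}$, and put
\[ \psi_n(t)=n^{-2}\log\E e^{tn\Tr f(M)},\qquad|t|\le1. \]
By (\ref{tail}) we may restrict the eigenvalues to a fixed compact interval. The large deviation principle for the log-gas (\cite[Theorem 2.6.1]{AGZ}, whose proof applies on an interval) and Varadhan's lemma then show that $\psi_n(t)$ converges. By Lemma \ref{lemvar}(a) for the tilted ensembles, $0\le\psi_n''\le1/(4(\Im z)^2)$. So $\psi_n'(0)$ converges as well. Hence $g_n(z)$ has a limit $g(z)$ depending only on $V$ and $\nu$, and $g_M(z)\to g(z)$ in probability.

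Next, (\ref{Theta}) gives
\[ \tr A^{j+1}G(z)=\tr A^jV'(M)G(z)-g_M(z)\tr A^jG(z)-\Theta(A^j). \]
Suppose that $\tr A^jf(M)$ converges in probability to a constant for every bounded continuous $f$. Then so does $\tr A^{j+1}G(z)$, by Lemma \ref{lemTheta}. Since $\|M\|\le L$ with high probability, the same follows for $\tr A^{j+1}f(M)$. Induction on $j$ gives the measure $\sigma$ of Theorem \ref{theo1}.

Define complex measures in the variable $a$ by
\[ \gamma_z(da)=\int_t\frac{\sigma(dt,da)}{z-t},\qquad\varpi_z(da)=\int_t\frac{V'(z)-V'(t)}{z-t}\,\sigma(dt,da). \]
The measure $\varpi_z$ depends continuously on $z$, and it is real for real $z$. The limit of (\ref{Theta}) is
\begin{equation}\label{limitloop}
(V'(z)-g(z)-a)\,\gamma_z(da)=\varpi_z(da).
\end{equation}
We introduce the random, the averaged and the limiting spectral curves through
\begin{gather*}
Q_M(z,m)=m-\tr\big[(V'(z)-m-A)^{-1}P(z)\big],\qquad Q_n=\E Q_M,\\
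Q(z,m)=m-\int\frac{\varpi_z(da)}{V'(z)-m-a}.
\end{gather*}
Consider a compact set on which $V'(z)-m$ stays away from the spectra of $A_n$. There $Q_M$ is bounded by a constant, and $\sup|Q_M-Q|\to0$ in probability. The same holds for derivatives in $m$, and in the analytic case for derivatives in $z$. By (\ref{limitloop}), $Q(z,g(z))=0$ whenever $V'(z)-g(z)\notin\supp\nu$.

\begin{proof}[Proof of Theorem \ref{theo1}]
The equation $Q(z,g(z))=0$ cannot hold when $|g(z)|$ is large, so $g$ is bounded on bounded subsets of $\HH$. Let $x_0\in\R$, and suppose that $\Im g(z)$ does not tend to $0$ as $z\to x_0$. Choose $z_j\to x_0$ with $g(z_j)\to m_0$ and $\Im m_0<0$. Then $y_0=V'(x_0)-m_0\in\HH$.

Since $\Im\gamma_{z_j}\le0$, equation (\ref{limitloop}) shows that the measure $(y_0-a)^{-1}\varpi_{x_0}(da)$ has non-positive imaginary part. Together with the imaginary part of $Q(x_0,m_0)=0$, this gives
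\begin{equation}\label{positivity}
\varpi_{x_0}\ge0,\qquad\int\frac{\varpi_{x_0}(da)}{|y_0-a|^2}=1 .
\end{equation}
It follows that
\begin{equation}\label{simple}
\Re\partial_mQ(x_0,m_0)=1-\Re\int\frac{\varpi_{x_0}(da)}{(y_0-a)^2}=2(\Im y_0)^2\int\frac{\varpi_{x_0}(da)}{|y_0-a|^4}>0 .
\end{equation}
So for $z$ in a small disk around $x_0$, the function $Q(z,\cdot)$ has exactly one zero $\hat g(z)$ near $m_0$. This zero is continuous in $z$, and it is analytic if $V$ is. The set where $g=\hat g$ is open and closed in the upper half-disk, and it contains $z_j$ for large $j$. Hence $g=\hat g$ on the half-disk.

Thus at every real point either $\Im g$ tends to $0$ or $g$ extends continuously. So $\Im g$ is continuous on $\overline\HH$, and $\rho=-\Im g/\pi$ has the stated properties.
\end{proof}

By continuity, $\varpi_x\ge0$ for all $x\in\supp\rho$. We also need to know that $g_n(z)$ lies close to the curve when $z$ is near the real axis.

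\begin{lem}\label{lemapprox}
Let $n\eta\ge1$, and suppose that $|z|$, $|g_n(z)|$ and the norm of $B=(V'(z)-g_n(z)-A)^{-1}$ are at most $K$. Then at the point $(z,g_n(z))$ we have
\begin{gather}
\|Q_M\|_2\le\frac C{n\eta},\label{weak}\\
|Q_n|\le\frac C{n\eta}\Big(\|\partial_mQ_M-\partial_mQ_n\|_2+\frac{\|\partial_m^2Q_M\|_2}{n\eta}+\theta\Big),\label{strong}
\end{gather}
where $C$ depends only on $K$ and $V$.
\end{lem}

\begin{proof}
Put $\beta=g_M(z)-g_n(z)$, and let $\mathcal G$ be the event $|\beta|\le1/(4K)$. By Lemma \ref{lemvar}(a), $\E|\beta|^j\le C_j(n\eta)^{-j}$ for every $j$, and so $\mathbb P(\mathcal G^c)\le C(n\eta)^{-3}$. On $\mathcal G$, formula (\ref{Theta}) gives
\[ Q_M(z,g_M(z))=\sum_{j\ge0}\beta^j\,\Theta(B^{j+1}). \]
By Lemma \ref{lemTheta}, the $L^2$ norm of this quantity on $\mathcal G$ is $O(\theta)$. This proves (\ref{weak}). Since $\E\Theta(B)=0$, its integral over $\mathcal G$ is $O(\theta/(n\eta))$.

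Now expand $Q_M(z,g_n(z)+\beta)$ to second order in $\beta$ and use $\E\beta=0$. The cubic remainder and the event $\mathcal G^c$ contribute $O((n\eta)^{-3})$, which is $O(\theta/(n\eta))$. This gives (\ref{strong}).
\end{proof}

\section{Local limit in the bulk}

In this section $\rho(x_0)>0$ and $b=\pi\rho(x_0)=-\Im m_0=\Im y_0$. We take $x_n\to x_0$, $m_n=\Re m_0$ and $\delta=1/n$, so that $\eps=1$.

\begin{prop}\label{propbulk}
There is a $\zeta_0\in\HH$ for which $s_n(\zeta_0)$ is bounded, and $R_n(\zeta,\om)\to e^{-ib(\zeta-\om)}$ on $\C\times\HH$.
\end{prop}

\begin{proof}
\emph{Step 1: the mean resolvent.}
By (\ref{simple}) there is a neighborhood of $(x_0,m_0)$ in which $Q_n(z,\cdot)$ has one zero $\hat g_n(z)$, with $\hat g_n\to\hat g$ uniformly and $|m-\hat g_n(z)|\le C|Q_n(z,m)|$. At a small fixed height $\eta$ we have $g_n-\hat g_n\to0$.

We decrease $\eta$ along vertical lines. As long as $(z,g_n(z))$ stays in the neighborhood, (\ref{strong}) gives
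\[ |g_n(z)-\hat g_n(z)|\le\frac{o(1)}{n\eta}+\frac C{(n\eta)^2}. \]
By continuity it does stay there for $n\eta\ge L_0$, if $L_0$ is a large constant. In particular Lemma \ref{lemcompact} applies, and we pass to a subsequence with limits $R,T,s_\infty$. After increasing $L_0$ we have, for $\Im\zeta\ge L_0$,
\begin{gather}
|s_\infty(\zeta)+ib|\le C(\Im\zeta)^{-2},\label{bulklaw}\\
|s_n(\zeta)+ib|\le b/2\quad\text{if }|\zeta|\le2\log^2n\text{ and $n$ is large}.\label{bulklaw2}
\end{gather}
Apply Lemma \ref{lemvar}(c), integrating along a path that rises to the height $|\zeta|+|\om|$. With (\ref{bulklaw}) and (\ref{CS}) we obtain
\begin{equation}\label{growth}
\limsup_n\big(\|F\|_2+|T_n|\big)\le C\Lambda^{3/2}e^{b\Im(\zeta-\om)},\qquad\Im\zeta,\ \Im\om\ge L_0 .
\end{equation}

\emph{Step 2: an equation for $T$.}
Fix $\zeta,\om$ with imaginary parts larger than $L_0$. Let $J(\om)$ be the right-hand side of (\ref{loopw}), and put
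\[ \mathcal E(t)=\exp\Big(i\int_0^t\big(V'(w+it'/n)-m_n-A\big)dt'\Big). \]
Then (\ref{loopw}) says that
\[ \frac d{dt}\big[\mathcal E(t)N(\om+it)\big]=i\mathcal E(t)J(\om+it). \]
We integrate this over $0\le t\le\log^2n$ and apply $\tr$. On this interval $\mathcal E(t)$ is bounded, and for fixed $t$ we have $\|\mathcal E(t)-e^{it(\Re y_0-A)}\|\to0$. By (\ref{bulklaw2}), (\ref{CS}) and Lemma \ref{lemvar},
\[ \tr|J(\om+it)|+n^{-1}\tr|N(\om+it)|\le C(1+t)^{3/2}e^{-bt/2}. \]
So the boundary term at $t=\log^2n$ tends to zero. The bounded random variable $\tr[\mathcal E(t)P(w+it/n)]$ converges in probability to $\int e^{it(\Re y_0-a)}\varpi_{x_0}(da)$, and $D$ is bounded in $L^2$. Dominated convergence gives an equation for $T$. In terms of $U(\om)=e^{-ib\om}T(\zeta,\om)$ it reads
\begin{equation}\label{Ueq}
(m_0-\partial_\om)U(\om)=-i\int_0^\infty\!\!\int e^{it(y_0-a)}\varpi_{x_0}(da)\,U(\om+it)\,dt .
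\end{equation}

\emph{Step 3: solution of the equation.}
By (\ref{growth}), $U$ has polynomial growth in the half-plane $\Im\om>L_0$. Hence $U(\om)=\langle\hat U,e^{i\xi\om}\rangle$ for a distribution $\hat U$ supported in $\xi\ge0$. Equation (\ref{Ueq}) becomes $Q(x_0,m_0-i\xi)\hat U=0$. Since $Q(x_0,m_0)=0$,
\[ Q(x_0,m_0-i\xi)=-i\xi\Big(1-\int\frac{\varpi_{x_0}(da)}{(y_0-a)(y_0+i\xi-a)}\Big). \]
For $\xi>0$ the integral has modulus less than $1$, by (\ref{positivity}). For $\xi=0$ the expression in parentheses is non-zero, by (\ref{simple}). So $\xi\hat U=0$, and $U$ is constant.

Put $\chi=-ib-s_\infty$. By (\ref{RT}) and analytic continuation, $T=\chi'(\zeta)e^{-ib(\zeta-\om)}$ on $\HH\times\HH$. Again by (\ref{RT}), the function
\[ e^{ib(\zeta-\om)}R(\zeta,\om)-(\om-\zeta)\chi(\zeta) \]
depends only on $\om-\zeta$. Let $\zeta\to i\infty$ with $\om-\zeta$ fixed. Then $\chi(\zeta)\to0$. Also $e^{ib(\zeta-\om)}F=\exp\int_\om^\zeta(s+ib)$ is bounded in $L^2$ by (\ref{growth}), and its exponent is small in $L^2$ by (\ref{bulklaw}) and Lemma \ref{lemvar}(a). So the function equals $1$, that is,
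\[ R(\zeta,\om)=e^{-ib(\zeta-\om)}\big(1+(\om-\zeta)\chi(\zeta)\big). \]

\emph{Step 4: $\chi$ vanishes.}
By Lemma \ref{lemvar}(b) and Hurwitz's theorem, $R$ has no zeros in $\HH\times\HH$. Suppose that $\chi\not\equiv0$. Then the point $\om=\zeta-1/\chi(\zeta)$ is never in $\HH$. So the meromorphic function $1/\chi(\zeta)-\zeta$ has non-negative imaginary part on $\HH$. Such a function is analytic, and it is $O(t)$ at $\zeta=it$ as $t\to\infty$. Hence $|\chi(it)|\ge c/t$ for large $t$, which contradicts (\ref{bulklaw}).

Therefore $\chi\equiv0$, and all subsequential limits of $R_n$ are equal to $e^{-ib(\zeta-\om)}$.
\end{proof}

\section{Local limit at an edge or a cusp}

Let $x_0$ be a regular edge ($k=2$) or a regular cusp ($k=3$). We put $\mm(\zeta)=e^{-2\pi i/k}\zeta^{1/k}$ for $\zeta\in\HH$, and
\[ \mathcal C=\{\zeta:\ \pi/20\le\arg\zeta\le19\pi/20\}. \]
Rescaling the integral for $g(z)-m_0$ and using the assumed behavior of $\rho$, we get
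\begin{equation}\label{gexp}
g(z)=m_0+\rho_1\mm(z-x_0)(1+o(1))\qquad\text{as }z\to x_0,\ z-x_0\in\mathcal C .
\end{equation}
By (\ref{reg1}), the functions $Q_M$, $Q_n$ and $Q$ are analytic near $(x_0,m_0)$. We insert (\ref{gexp}) in $Q(z,g(z))=0$. It follows that at $(x_0,m_0)$ we have $\partial_m^jQ=0$ for $j<k$, and
\[ c_0:=\partial_zQ=-\frac{\rho_1^k}{k!}\partial_m^kQ=\rho_1^k\int\frac{\varpi_{x_0}(da)}{(y_0-a)^{k+1}} . \]
Recall that $\varpi_{x_0}\ge0$. This measure is not zero, because $\partial_mQ=0$. Hence $c_0\ne0$ at a cusp. At an edge, $c_0\ne0$ is condition (\ref{reg2}).

\begin{remark}
Let the edge $x_0$ be the rightmost point of $\supp\rho$. Then $\gamma_{x_0}$ is a positive measure with the same support as $\nu$, and $(y_0-a)\gamma_{x_0}=\varpi_{x_0}\ge0$. So $y_0\ge\max\supp\nu$, and (\ref{reg1}) implies (\ref{reg2}). Moreover $y_0$ cannot be an atom of $\nu$. If it were, (\ref{limitloop}) would give $\varpi_x(\{y_0\})\asymp(x-x_0)^{1/2}$ as $x\downarrow x_0$, whereas $\varpi_x$ is analytic in $x$. This proves the two facts stated in the introduction.
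\end{remark}

Since $c_0\ne0$, the zero set of $Q_n$ near $(x_0,m_0)$ is a graph $z=Z_n(m)$. The functions $Z_n$ are real on the real axis, and they converge uniformly to
\[ Z(m)=x_0+\rho_1^{-k}(m-m_0)^k+\cdots. \]
With $\delta=(\rho_1n)^{-k/(k+1)}$ we have $\delta=(\eps/\rho_1)^k$. We define $m_n\to m_0$, $x_n$ and $\tau_n$ by
\begin{equation}\label{centre}
Z_n^{(k-1)}(m_n)=0,\qquad x_n=Z_n(m_n),\qquad\tau_n=\eps Z_n'(m_n)/\delta .
\end{equation}
At an edge $\tau_n=0$, and we put $\tau=0$. At a cusp we assume that $\tau_n\to\tau$. Then
\begin{equation}\label{Hlimit}
\delta^{-1}\big(Z_n(m_n+\eps\xi)-x_n\big)\to H(\xi):=\xi^k+\tau\xi .
\end{equation}
Finally we write
\begin{equation}\label{division}
Q_M(z,m)=U_M(z,m)\,(z-Z_n(m))+\phi_M(m),\qquad\phi_M(m)=Q_M(Z_n(m),m).
\end{equation}
Both $U_M$ and $\phi_M$ are analytic and bounded near $(x_0,m_0)$, and $U_M(x_n,m_n)\to c_0$ in probability.

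\begin{lem}\label{lemedge}
\begin{enumerate}
\item[\rm(a)] $\|\phi_M^{(j)}(m_n)\|_2\le Cn^{-9/10}$ for $0\le j\le k$.
\item[\rm(b)] $\limsup_n|s_n(\zeta)-\mm(\zeta)|=o(|\zeta|^{1/k})$ as $\zeta\to\infty$ in $\mathcal C$.
\end{enumerate}
\end{lem}

\begin{proof}
For $z\in x_n+\mathcal C$ put $r=|z-x_n|$ and
\[ d(z)=r^{-1/k}\,|g_n(z)-m_n-\rho_1\mm(z-x_n)| . \]
Fix a small $d_0\le\rho_1/4$. Suppose that $d(z)\le d_0$, and that $r\ge\delta$ is small. We have $|Q_n(z,m)|\asymp|z-Z_n(m)|$. Taylor expansion of $Z_n$ at $m_n$ therefore gives
\begin{equation}\label{stab}
d(z)\le C\Big(\frac{|Q_n(z,g_n(z))|}r+r^{1/k}+\Big(\frac\delta r\Big)^{2/3}\Big)+o(1),
\end{equation}
with $C$ independent of $d_0$.

By (\ref{gexp}), there are arbitrarily small fixed $r_0$ such that $d\le d_0/2$ on $r=r_0$ for large $n$. We now decrease $r$ along rays. By (\ref{weak}) we have $|Q_n|\le C/(nr)$. So (\ref{stab}) and continuity show that $d\le d_0$ for $n^{-1/3}\le r\le r_0$. In this range, (\ref{weak}) and (\ref{division}) give $\|\phi_M(g_n(z))\|_2\le C/(nr)$.

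Let $\varrho=n^{-1/100}$, and apply this bound at $z_l=x_n+i(2^l\varrho)^k$ for $l=1,\dots,100$. The points $g_n(z_l)$ lie within $C\varrho$ of $m_n$, and their mutual distances are at least $c\varrho$. At these points $\phi_M$ differs from its Taylor polynomial of degree $99$ by $O(\varrho^{100})=O(1/n)$. Lagrange interpolation gives
\[ \|\phi_M^{(j)}(m_n)\|_2\le Cn^{-1}\varrho^{-k-j}, \]
which proves (a).

Now let $\delta\le r\le r_0$ and $d(z)\le d_0$. From (a), (\ref{centre}) and (\ref{division}) we obtain
\[ \|\partial_m^jQ_M(z,g_n(z))\|_2\le Cr^{1-j/k},\qquad j=1,2. \]
We also have $1/(nr)\le Cr^{1/k}(\delta/r)^{1+1/k}$ and $\theta\le Cr^{1/k}/(nr)$. Hence (\ref{strong}) gives
\[ |Q_n(z,g_n(z))|\le Cr(\delta/r)^{1+1/k}. \]
By (\ref{stab}) and continuity, $d\le d_0$ holds down to $r=L_0\delta$, with $L_0$ depending on $d_0$. Since $d_0$ can be taken arbitrarily small, (b) follows.
\end{proof}

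To describe the limit we need two special functions. For $k=2$ let $p=\Ai$ and $h=\pi(\Bi-i\Ai)$. For $k=3$ let $p$ be as in Theorem \ref{theo3}, and let
\[ h(\om)=\int_{e^{-3\pi i/4}\infty}^{e^{-\pi i/4}\infty}e^{-\om\xi+\xi^4/4+\tau\xi^2/2}d\xi . \]
With the polynomial $H[\xi,\xi']=(H(\xi)-H(\xi'))/(\xi-\xi')$ we put
\[ R_*(\zeta,\om)=-H[\partial_\zeta,-\partial_\om]\,p(\zeta)h(\om). \]
The following facts come from the standard saddle point asymptotics of Airy and Pearcey integrals.
\begin{enumerate}
\item[(i)] The function $p$ spans the solutions of $H(\partial_\zeta)f=\zeta f$ that are bounded on $[0,\infty)$ if $k=2$, and on $\R$ if $k=3$.
\item[(ii)] The function $h$ spans the solutions of $H(-\partial_\om)f=\om f$ that tend to zero along the positive imaginary axis.
\item[(iii)] For fixed $t$ we have $R_*(\zeta,\zeta+t)=e^{-t\xi_0}(1+o(1))$ as $\zeta\to i\infty$, where $\xi_0\sim\mm(\zeta)$ is a root of $H(\xi)=\zeta$.
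\end{enumerate}
The two differential equations give $(\partial_\zeta+\partial_\om)R_*=(\om-\zeta)p(\zeta)h(\om)$. So $R_*(\zeta,\zeta)$ is constant, and by (iii) it equals $1$.

\begin{prop}\label{propedge}
There is a $\zeta_0\in\HH$ for which $s_n(\zeta_0)$ is bounded, and $R_n\to R_*$ on $\C\times\HH$.
\end{prop}

\begin{proof}
The first claim follows from Lemma \ref{lemedge}(b). We pass to a subsequence with limits $R,T,s_\infty$.

\emph{Step 1: equations for $T$.}
Let $B=(V'(w)-m_n-A)^{-1}$, which is bounded by (\ref{reg1}). Let $J$ be the right-hand side of (\ref{loopw}). Iterating (\ref{loopw}) gives
\[ N=\sum_{j<l}(-\eps B\partial_\om)^jBJ+(-\eps B\partial_\om)^lN . \]
We estimate in the norm $\tr|\cdot|$, locally uniformly on $\HH\times\HH$. Everything is analytic, so estimates pass to derivatives.

We have $N=O(1/\delta)$, so the last term is $O(\eps\delta)$ if $l$ is large. We also have $J=\E[DP(w)]+O(\eps\delta)$, since $1/n=\eps\delta$. The terms with $j>k$ are $O(\eps\delta)$, and so are those in which a derivative falls on $B$ or on $P(w)$. Comparing traces with $\tr N=(m_n-\eps\partial_\om)T_n$, we find
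\[ \sum_{j=0}^k\frac{\eps^j}{j!}\,\E\big[\partial_m^jQ_M(w,m_n)\,(-\partial_\om)^jD\big]=O(\eps\delta). \]
By (\ref{Hlimit}), (\ref{division}) and Lemma \ref{lemedge}(a), the random variable $\delta^{-1}\eps^j\partial_m^jQ_M(w,m_n)/j!$ converges in $L^2$ to the coefficient of $\xi^j$ in $c_0(\om-H(\xi))$. The derivatives of $D$ are bounded in $L^2$. We divide by $\delta$ and let $n\to\infty$. The same argument applies to (\ref{loopz}), and we obtain
\begin{equation}\label{odes}
H(-\partial_\om)T=\om T,\qquad H(\partial_\zeta)T=\zeta T .
\end{equation}
By analytic continuation these equations hold on $\C\times\HH$.

\emph{Step 2: selection of the solution.}
By Lemma \ref{lemvar}(c),
\begin{equation}\label{edgegrowth}
\limsup_n\|F(\zeta,\om)\|_2\le\Lambda^{3/2}\exp\Big(\Re\int_\om^\zeta s_\infty\Big).
\end{equation}
By Lemma \ref{lemedge}(b), a primitive of $s_\infty$ behaves like $\frac k{k+1}\zeta\mm(\zeta)(1+o(1))$ at infinity in $\mathcal C$. The real part of $\zeta\mm(\zeta)$ is positive on the imaginary axis. It is negative on the ray $\arg\zeta=\pi/12$, and for $k=3$ also on the ray $\arg\zeta=11\pi/12$.

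Hence, for fixed $\zeta\in\HH$, $R(\zeta,\om)$ tends to zero on unit disks whose centers move up the imaginary axis. Since $|F|$ increases with $|\Im\zeta|$, for fixed $\om$ it also tends to zero on unit disks in $\zeta$ whose centers tend to $+\infty$ along the real axis. For $k=3$ the same holds at $-\infty$. These limits are locally uniform in the fixed variable, so by (\ref{RT}) and Cauchy's estimates $T$ tends to zero along the same rays. From (\ref{odes}), (i) and (ii) we conclude that $T=c\,p(\zeta)h(\om)$ for a constant $c$.

It follows that $R-cR_*$ is an entire function of $\om-\zeta$. Take $\om=\zeta+it$ with $t>0$ fixed, and let $\zeta\to i\infty$. Since $\Im\mm(\zeta)\to-\infty$, we have $R\to0$ by (\ref{edgegrowth}) and $R_*\to0$ by (iii). So $R=cR_*$, and $c=1$ because $R(\zeta,\zeta)=1$.
\end{proof}

\section{Proof of Theorems \ref{theo2}, \ref{theo3} and \ref{theo4}}

It remains to pass from $R_n$ to the kernel. From here on $V$ is the original potential. We allow any polynomial ensemble with a density of the form (\ref{jpdf}) in which $I$ is an entire symmetric function and a positive mixture of exponentials $e^{\langle t,\la\rangle}$ with $t\in\R^n$. This class includes the eigenvalues of $M$ in (\ref{model}) and of $M_1$ in (\ref{twomatrix}).

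\begin{prop}\label{propkernel}
Suppose that $s_n(\zeta_0)$ is bounded and that $R_n\to R$ on $\C\times\HH$, where $R$ is entire. Then, uniformly for $u,v$ in compact subsets of $\R$,
\begin{equation}\label{jump}
\delta\hat K_n(x_n+\delta u,x_n+\delta v)\to\frac{\overline{R(u,v)}-R(u,v)}{2\pi i(u-v)} .
\end{equation}
\end{prop}

\begin{proof}
Let $\la'=(\la_1,\dots,\la_{n-1})$, and put
\[ d(\zeta)=e^{-m_n\zeta/\eps}\prod_{j<n}(\zeta-\tilde\la_j),\qquad\mathcal I(\om)=e^{2m_n\om/\eps}I(\la',w)e^{-nV(w)} . \]
Given $\la'$, the variable $\tilde\la_n$ has density $d^2\mathcal I/\mathcal N$, where $\mathcal N=\int_\R d^2\mathcal I$. We claim that
\begin{equation}\label{kernelformula}
\delta\hat K_n(z,w)=n\,\E\big[d(\zeta)d(\om)\mathcal I(\om)/\mathcal N\big]
\end{equation}
for real $\om$. Indeed, remove the factor $\delta e^{-nm_n(z-w)}$ from the right-hand side. What remains is a polynomial of degree $<n$ in $z$ and lies in the span of the $f_j$ in $w$. It reproduces polynomials of degree $<n$ by Lagrange interpolation at the eigenvalues.

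Let $\mathcal I_0$ be $\mathcal I$ with $V$ replaced by its tangent line at $x_n$. Since $n\delta^2\to0$, we have $\mathcal I/\mathcal I_0\to1$ on bounded real sets. Replacing $\mathcal I(\om)$ by $\mathcal I_0(\om)$ in (\ref{kernelformula}) gives an entire function $\mathcal K_n(\zeta,\om)$. We show that these functions are uniformly bounded for $|\zeta|,|\om|\le r$.

The function $\mathcal I_0$ is a positive mixture of exponentials. So it is convex on $\R$, and $|\mathcal I_0(\om)|\le\mathcal I_0(\Re\om)$. Consequently one of the intervals $[r,r+1]$ and $[-r-1,-r]$, call it $\mathcal J$, satisfies
\[ \max_{|\om|\le r}|\mathcal I_0(\om)|\le\min_{\mathcal J}\mathcal I_0. \]
Put $S'=|d'(\zeta_0)/d(\zeta_0)|$, so that $S'\le S+C$. Expand each term $\log|\zeta-\tilde\la_j|$ to first order at $\zeta_0$. The remainder is at most $C|\zeta_0-\tilde\la_j|^{-2}$ for $|\zeta|\le r$, and its integral over $\mathcal J$ is at least $-C|\zeta_0-\tilde\la_j|^{-2}$. Summing over $j$ and using Jensen's inequality, we get
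\[ \max_{|\zeta|\le r}|d(\zeta)|^2\le e^{CS'}\exp\int_{\mathcal J}\log d^2\le e^{CS'}\int_{\mathcal J}d^2 . \]
Therefore, by symmetry of the density and Lemma \ref{lemcompact},
\[ |\mathcal K_n|\le Cn\,\E\big[e^{CS'};\,|\tilde\la_n|\le r+1\big]\le C\,\E\big[e^{CS}\#\{j:|\tilde\la_j|\le r+1\}\big]\le C\,\E[Se^{CS}]\le C . \]

Let $\mathcal K$ be a subsequential limit of $\mathcal K_n$, and fix $\zeta\in\HH$ with $|\zeta|>r$. By Lemmas \ref{lemvar}(c) and \ref{lemcompact}, there is an $l$ such that $|R_n(\zeta,\om)|\le C|\Im\om|^{-l}$ on the circle $|\om|=r$. Let $\varphi$ be a polynomial that vanishes to order $l+1$ at $\pm r$. From (\ref{cauchy}) we obtain
\[ \oint_{|\om|=r}\varphi(\om)\frac{R_n(\zeta,\om)}{\zeta-\om}\,d\om=2\pi i\int_{-r}^r\varphi(v)\,\delta\hat K_n(z,x_n+\delta v)\,dv . \]
We let $n\to\infty$ by dominated convergence. On the lower semicircle the limit of $R_n$ is $\overline{R(\bar\zeta,\bar\om)}$. Deforming both semicircles onto $[-r,r]$ and varying $\varphi$, we find
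\[ \mathcal K(\zeta,v)=\frac{\overline{R(\bar\zeta,v)}-R(\zeta,v)}{2\pi i(\zeta-v)},\qquad-r<v<r . \]
This determines the entire function $\mathcal K$, and (\ref{jump}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
By Proposition \ref{propbulk}, we may apply (\ref{jump}) with $R=e^{-ib(\zeta-\om)}$ and $b=\pi\rho(x_0)$. The limit is $\sin b(u-v)/(\pi(u-v))$. Rescaling $u$ and $v$ by $\rho(x_0)$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo3}]
By Proposition \ref{propedge}, we may apply (\ref{jump}) with $R=R_*$. Since $p$ is real on $\R$, the limit is
\[ \frac{H[\partial_u,-\partial_v]\,p(u)q(v)}{u-v},\qquad q(v)=\frac{h(v)-\overline{h(v)}}{2\pi i}. \]
For $k=2$ we have $q=-\Ai$ and $H[\xi,\xi']=\xi+\xi'$, which gives (a). For $k=3$ the function $q$ is the one in the theorem, and $H[\xi,\xi']=\xi^2+\xi\xi'+\xi'^2+\tau$, which gives (b).
\end{proof}

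\begin{proof}[Proof of Theorem \ref{theo4}]
Given $M_2$, the matrix $M_1$ has the law (\ref{model}) with $A=cM_2$. By (\ref{tail}) with $\alpha=|c|\,\|M_2\|$ and the growth of $V$, there is an $L$ such that
\[ \mathbb P\big(\|M_1\|\ge\max(L,\|M_2\|)\big)\le e^{-n}. \]
The same holds with the two matrices interchanged. So both norms are at most $L$ with probability at least $1-2e^{-n}$.

The eigenvalues of $M_2$ form a polynomial ensemble. The argument at the start of Section 4, now with the large deviation principle for two independent log-gases, shows that the eigenvalue distribution of $cM_2$ converges in probability to a deterministic measure $\nu$. Let $\rho$ be the density that Theorem \ref{theo1} associates with $V$ and $\nu$. Passing to almost surely convergent subsequences, we may apply Theorem \ref{theo1} and Proposition \ref{propbulk} conditionally on $M_2$. Thus $\rho$ is the limiting density of $M_1$. Moreover, if $\rho(x_0)>0$, then $s(\zeta_0)$ is tight and $\E[F\mid M_2]\to e^{-ib(\zeta-\om)}$ in probability.

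Now apply Section 2 to the polynomial ensemble formed by the eigenvalues of $M_1$. The variable $s(\zeta_0)$ is tight and has bounded variance, so $s_n(\zeta_0)$ is bounded. Then $F$ is bounded in $L^2$ by Lemma \ref{lemcompact}, and hence $R_n\to e^{-ib(\zeta-\om)}$. Proposition \ref{propkernel} completes the proof.
\end{proof}

\end{document}
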